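\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\newcommand{\Tmix}{{\rm T}_{\rm mix}}
\newcommand{\Trmix}{{\rm T}_{\rm rmix}}
\newcommand{\Thit}{{\rm T}_{\rm hit}}
\newcommand{\Trel}{{\rm T}_{\rm rel}}
\newcommand{\Talg}{{\rm T}_{\rm alg}}
\newcommand{\dtv}{d_{\rm TV}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\sf #1}}

\begin{document}
\title{Mixing and hitting times as lower bounds\\ for quantum algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
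\maketitle

\begin{abstract}
\noindent We show that a quantum algorithm with local access to a Markov chain cannot, in general, beat its mixing time. Consider bounded-degree graphs with relaxation time at most $\tau$ whose vertices are named by $b$-bit strings, where $b\geq 200\log_2\tau$. Producing a nearly uniform vertex from a given one requires order $\tau b$ quantum queries, which is what the random walk needs. So does finding a vertex in a marked set that contains almost all vertices. This refutes the conjectured general quadratic speedup of mixing. We also treat every irreducible finite chain with rational transition probabilities, reversible or not. The quantum query complexity of sampling, over all graphs that project onto the chain, is exactly its time-averaged mixing time, and hence is comparable to the hitting time of large sets. The key tool is that, on a random lift, any quantum algorithm behaves like a non-backtracking walk run for a random number of steps.
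\end{abstract}

\section{Introduction}\label{sec:intro}

This paper continues the study of quantities that are equivalent to the mixing time of a finite Markov chain. Aldous \cite{Aldous} and Aldous, Lov\'asz and Winkler \cite{ALW} found many such quantities. Oliveira \cite{Oliveira} and Peres and Sousi \cite{PS} added the largest expected hitting time of a large set. One lesson of that work is algorithmic: following the chain and stopping it by the cleverest possible rule saves only a constant factor over stopping it blindly. We prove that the same lower bound applies to every algorithm that accesses the chain locally, even on a quantum computer. In particular, there is no general quadratic quantum speedup of mixing, which answers a question of Richter \cite{Richter}.

\begin{remark}[Scope]
Our results are unconditional lower bounds in the query model. They apply to any algorithm that learns about the chain by asking for its transitions. They do not exclude speedups that exploit an explicit description of a particular chain.
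\end{remark}

We first fix notation; see \cite{LPW} for background. Time is discrete. Let $P$ be an irreducible transition matrix on a finite set $E$, with stationary distribution $\pi$. Write $\dtv$ for total variation distance and $H_A$ for the hitting time of $A\subset E$. With $M_1(t)$ denoting the set of probability measures on $\{0,\dots,t\}$, define
\begin{align*}
\Tmix^P(\delta)&=\min\{t:\ \forall x\in E,\ \dtv(P^t(x,\cdot),\pi)\leq\delta\},\\
\Trmix^P(\delta)&=\min\Big\{t:\ \exists\mu\in M_1(t),\ \forall x\in E,\ \dtv\Big(\sum_{\ell=0}^t\mu_\ell P^\ell(x,\cdot),\pi\Big)\leq\delta\Big\},\\
\Thit^P(\alpha)&=\max\{\EE_x[H_A]:\ x\in E,\ A\subset E,\ \pi(A)\geq\alpha\}.
\end{align*}
For reversible $P$ with second largest eigenvalue $\lambda_2$, the relaxation time is $\Trel^P=1/(1-\lambda_2)$. Our starting point is the following result, in its discrete-time form.

\begin{theorem}[Oliveira \cite{Oliveira}; Peres and Sousi \cite{PS}]\label{thm:known}
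Fix $0<\alpha<1/2$. For all irreducible finite chains, $\Trmix^P(1/4)$ and $\Thit^P(\alpha)$ agree up to positive factors that depend only on $\alpha$. If $P$ is reversible and $P(x,x)\geq1/2$ for all $x$, the same holds for $\Tmix^P(1/4)$ and $\Thit^P(\alpha)$.
\end{theorem}

\step{Local access.} A \emph{graph of degree $d$} is a finite directed multigraph $G$, loops allowed, with all in-degrees and out-degrees equal to $d$. Its vertex set is $V$, and $P_G$ is the transition matrix of its simple random walk. The uniform distribution on $V$ is stationary for $P_G$. We call $G$ \emph{undirected} if $P_G$ is symmetric.

The vertices receive distinct \emph{names} in $\{0,1\}^b$. An algorithm is given the name of a starting vertex $o$ and an oracle $\sO$. If $u$ is the name of a vertex, then $\sO(u)$ is the bit $1$ followed by the sorted list of the names of its $d$ out-neighbours, with multiplicity. Otherwise $\sO(u)$ is the zero string.

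A \emph{quantum algorithm with $T$ queries} acts on a finite-dimensional Hilbert space $\sH$ with orthonormal basis $\ket{u,a,\omega}$. Here $u\in\{0,1\}^b$ is the name register, $a$ is the answer register and $\omega$ is workspace. The algorithm starts with the name of $o$ in the first register and zeros elsewhere. It applies fixed unitaries $U_0,\dots,U_T$, and between any two consecutive ones it applies the query
\[\ket{u,a,\omega}\mapsto\ket{u,a\oplus\sO(u),\omega}.\]
Finally it measures the name register and outputs the result.

This is the standard model. It includes classical randomized algorithms and intermediate measurements. One step of Szegedy's quantum walk \cite{Szegedy} costs $O(1)$ queries. At bounded degree, running a continuous-time quantum walk for time $t$ with error $\epsilon$ costs $O(t+\log(1/\epsilon))$ queries \cite{LC}.

\step{Results for reversible chains.} Let $\sG(\tau,b)$ be the class of connected undirected graphs of degree $8$, with $b$-bit names and relaxation time at most $\tau$. On such a graph the lazy random walk mixes in $O(\tau b)$ steps. In the same expected time it hits any set containing half of the vertices. Richter \cite{Richter} asked whether quantum walks can reduce the classical bound $O(\Trel\log(1/\min\pi))$ to $O(\sqrt{\Trel}\log(1/\min\pi))$, and gave evidence that they can. The positive answer has since circulated as a conjecture; see for instance \cite{OBD}. It would give $O(\sqrt\tau\,b)$ queries on $\sG(\tau,b)$. We prove in Section~\ref{sec:reversible} that only a constant factor can be saved.

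\begin{theorem}\label{thm:main}
There are universal constants $c,\tau_0>0$ such that the following holds whenever $\tau_0\leq\tau\leq2^{b/200}$. For every quantum algorithm with at most $c\,\tau b$ queries, there exist a graph in $\sG(\tau,b)$, a starting vertex and a set $A\subset V$ with
\[|A|\geq(1-2^{-cb})\,|V|\quad\text{and}\quad\PP(\text{the output names a vertex of }A)\leq2^{-cb}.\]
This remains true if each query also reveals whether $u$ names a vertex of $A$.
\end{theorem}

Thus both sampling and hitting a large marked set have quantum query complexity $\Theta(\tau b)$.

\begin{remark}
Most strings are not names, as is usual in Markov chain Monte Carlo, where valid states are hard to guess. If every string were a name, sampling would be trivial. The graphs in our proof have between $2^{b/6}$ and $2^{b/4}$ vertices, so the lower bound is also of order $\tau\log|V|$.
\end{remark}

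\step{Results for general chains.} Theorem~\ref{thm:main} concerns the worst case over a class. There is also an exact statement for each individual chain. A \emph{cover} of $P$ is a connected graph $G$ together with a map $\kappa:V\to E$ such that
\[P_G(v,\kappa^{-1}(y))=P(\kappa(v),y)\qquad(v\in V,\ y\in E).\]
In other words, $\kappa$ maps the walk on $G$ to the chain $P$. It therefore maps the uniform distribution to $\pi$. An algorithm is \emph{$\delta$-accurate} on a cover if, for all namings, all starting vertices and all $A\subset E$, it outputs the name of a vertex of $\kappa^{-1}(A)$ with probability at least $\pi(A)-\delta$. Any algorithm whose output is within $\delta$ of uniform has this property.

Let $\Talg^P(\delta)$ be the least $T$ such that, for each choice of $d$, $b$ and $|V|$, some quantum algorithm with $T$ queries is $\delta$-accurate on all covers with these parameters. The algorithm may depend on $P$, but it is not told $\kappa$. We prove in Section~\ref{sec:general}:

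\begin{theorem}\label{thm:general}
For every irreducible $P$ with rational entries and every $0<\delta<1$,
\[\Talg^P(\delta)=\Trmix^P(\delta).\]
If $P$ is reversible, the equality persists when only undirected covers are allowed.
\end{theorem}

By Theorem~\ref{thm:known}, $\Talg^P(1/4)$ is therefore comparable to $\Thit^P(\alpha)$ for all such chains, and to $\Tmix^P(1/4)$ for the lazy reversible ones.

\subsection{Discussion of the results}\label{sec:discussion}

Theorem~\ref{thm:general} says that running the chain for a suitable random time is an optimal sampling algorithm, down to the last query. The obstruction also occurs for single-site dynamics. The \emph{Metropolis chain} on $S\subset\{0,1\}^n$ picks a uniformly random coordinate and flips it if the result lies in $S$.

\begin{corollary}\label{cor:cube}
There are universal constants $c,C>0$ with the following property. Let $n$ be even and $Cn^3\leq\tau\leq2^{n/400}$. Consider a quantum algorithm that receives one point of a set $S\subset\{0,1\}^n$ and a membership oracle for $S$. Suppose its output is within total variation distance $1/2$ of uniform on $S$ whenever the Metropolis chain on $S$ is irreducible with relaxation time at most $\tau$. Then it makes at least $c\,\tau/n^2$ queries.
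\end{corollary}

The known quadratic speedups use more than a starting state. Quantum walk search \cite{Szegedy,AGJK} finds a marked set in about the square root of its stationary hitting time, but it begins in a coherent superposition representing $\pi$. The sampler of Wocjan and Abeyesinghe \cite{WA} is given a slowly varying sequence of chains. Theorem~\ref{thm:main} shows that such additional resources cannot simply be removed.

The earlier quantum lower bounds for mixing that we know come from the diameter or the conductance \cite{AAKV}, and are consistent with a quadratic speedup. Preparing the coherent superposition is a different task, for which there is evidence of hardness even when the chain mixes rapidly \cite{AT}. For classical algorithms, the closest result we know is due to Chierichetti and Haddadan \cite{CH}. They proved a worst-case lower bound of order the mixing time multiplied by the average degree for sampling a uniform vertex.

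Some relation between $\tau$ and the size of the graph is needed in Theorem~\ref{thm:main}. At bounded degree, an algorithm of Apers \cite{Apers} samples with about $(|V|\tau)^{1/3}$ queries, up to logarithmic factors. This beats the random walk when $|V|$ is well below $\tau^2$. We have not optimized our exponents.

\begin{question}
Are $\tau^{1-o(1)}$ quantum queries already needed for graphs with $\tau^{2+o(1)}$ vertices?
\end{question}

\subsection{Steps of the proof}

The main step is Lemma~\ref{lem:lift}, proven in Section~\ref{sec:lift}. We hide a given graph under a random lift with random names, and show that the algorithm's output projects to the endpoint of a non-backtracking walk with at most $T$ steps. On a tree this follows from symmetry. The difficulty is that our lifts have cycles much shorter than $T$, and a quantum algorithm can explore all short paths in superposition. Such interference can give exponential speedups on other graphs with random names \cite{CCDFGS}.

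We remove the difficulty in two stages. First we replace the algorithm by an ideal version that cannot guess names. This is a variant of Zhandry's method of recording queries \cite{Zhandry2}. The ideal version makes sense on lifts of any size, including those with more vertices than there are names, and on the infinite tree.

Second, we show that its averaged output probabilities are bounded rational functions of the size of the lift. Such functions converge quickly to their value at infinity. This is the polynomial method of Aaronson and Shi \cite{AS}, in the form used by Zhandry \cite{Zhandry1} and by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. Ambainis, Childs and Liu \cite{ACL} applied the polynomial method to testing bounded-degree graphs. The counting formula for lifts is standard; see \cite{LP}.

Section~\ref{sec:general} deduces Theorem~\ref{thm:general}. Section~\ref{sec:reversible} applies the lemma to a subdivided expander, and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:cube}. An Appendix contains the polynomial estimate.

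\section{Quantum algorithms on a random lift}\label{sec:lift}

Let $F$ be the free group on $s_1,\dots,s_r$. We treat two cases together: the \emph{directed case} $\Sigma=\{s_1,\dots,s_r\}$ and the \emph{undirected case} $\Sigma=\{s_1^{\pm1},\dots,s_r^{\pm1}\}$. Put $d=|\Sigma|$. A finite set $X$ with a right action of $F$, that is, with $r$ permutations, is a graph of degree $d$. It has an edge from $x$ to $xs$ for each $s\in\Sigma$.

Let $W_\ell$ be the set of reduced words of length $\ell$ in the letters of $\Sigma$, and define
\[\nu_\ell(x,A)=\frac{|\{w\in W_\ell:\ xw\in A\}|}{|W_\ell|}\qquad(x\in X,\ A\subset X).\]
This is the $\ell$-step law of the simple random walk in the directed case, and of the non-backtracking walk in the undirected case.

Write $[M]=\{1,\dots,M\}$. The \emph{random lift} $X_M$ is the set $X\times[M]$ with the action
\[(x,m)s_i=(xs_i,\rho_{x,i}(m)),\]
where the $\rho_{x,i}$ are independent uniform permutations of $[M]$. We assign independent uniform strings in $\{0,1\}^b$ to its vertices. Since these may coincide, we agree that a string \emph{names} $v$ only if it is assigned to $v$ and to no other vertex. The oracle returns zero on strings that name no vertex. On a string that names $v$, it returns the bit $1$ and the sorted strings assigned to the out-neighbours of $v$.

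\begin{lemma}\label{lem:lift}
Fix $\Sigma$, $b$ and a quantum algorithm with $T$ queries. There exist $\mu_0,\dots,\mu_T\geq0$ with $\sum_\ell\mu_\ell\leq1$ and the following property. Take any finite $F$-set $X$, any $x_0\in X$, $A\subset X$ and $M\geq1$, and run the algorithm on $X_M$ from $o=(x_0,1)$. Then
\[\Big|\PP(\text{the output names a vertex of }A\times[M])-\sum_{\ell=0}^T\mu_\ell\,\nu_\ell(x_0,A)\Big|\leq\epsilon,\]
where the probability includes the choice of the lift and the strings, and
\begin{equation}\label{eq:error}
\epsilon=\frac{9\,(2d(T+1))^8}{M}+\frac{10\,(T+1)\,|X|^2M^2}{2^{b/2}}.
\end{equation}
\end{lemma}

\begin{remark}
The weights $\mu_\ell$ do not depend on $X$ or $x_0$. Moreover, $\epsilon$ is small already for $M$ and $2^b$ polynomial in $d$, $T$ and $|X|$. A lift with no cycles of length less than $T$ would be exponentially large in $T$, and would not prove Theorem~\ref{thm:main}.
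\end{remark}

\begin{proof}
We keep the random strings in additional quantum registers, one for each vertex. We then change the query slightly, so that it only acts at vertices the algorithm has already reached.

\step{Notation.} Let $N=2^b$ and $\phi=N^{-1/2}\sum_u\ket u\in\mathbb{C}^N$. Below, $V$ is either a fixed realization of a lift, with root $o=(x_0,1)$, or the tree $W=\bigcup_\ell W_\ell$, whose root $o$ is the empty word. In both cases $vs\in V$ is defined for $v\in V$ and $s\in\Sigma$. For finite $B\subset V$ put
\[\sH_B=\sH\otimes(\mathbb{C}^N)^{\otimes B}.\]
If $B\subset B'$, we embed $\sH_B$ in $\sH_{B'}$ by placing $\phi$ in each new factor. Let $\sH_V$ be the union of these spaces. The initial state is
\[\psi_0=N^{-1/2}\sum_u\ket{u,0,0}\otimes\ket u\ \in\ \sH_{\{o\}}.\]
Let $R_v$ be the operator that reads the strings in the factors $vs$, $s\in\Sigma$, and adds the bit $1$ and their sorted list to the answer register, modulo $2$. It is unitary and self-adjoint, and it depends only on the multiset of out-neighbours of $v$.

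\step{The actual algorithm.} Suppose $V$ is finite. Let $e_u$ be the orthogonal projection of $\mathbb{C}^N$ onto $\ket u$. Define
\begin{equation}\label{eq:Pi}
\Pi_v=\sum_u\ket u\langle u|\otimes e_u^{(v)}\otimes\bigotimes_{w\neq v}(I-e_u)^{(w)},
\end{equation}
where $\ket u\langle u|$ acts on the name register and superscripts indicate tensor factors. This is the projection onto the event that the name register names $v$. It commutes with $R_v$, so the query, controlled by the stored strings, is
\[O=I+\sum_v\Pi_v(R_v-I)\Pi_v.\]
Put $\psi=U_TOU_{T-1}\cdots OU_0\psi_0$. Averaged over the strings, the probability that the output names a vertex of $D\subset V$ is
\[p_V(D)=\Big\|\sum_{v\in D}\Pi_v\psi\Big\|^2.\]

\step{The ideal algorithm.} Let $\tilde e_u$ be the orthogonal projection onto the line spanned by $\ket u-N^{-1/2}\phi$. This line is orthogonal to $\phi$, and its angle with $\ket u$ has sine $N^{-1/2}$. Hence
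\begin{equation}\label{eq:etilde}
\tilde e_u\phi=0\quad\text{and}\quad\|e_u-\tilde e_u\|=N^{-1/2}.
\end{equation}
Define $\tilde\Pi_v$ by \eqref{eq:Pi} with $\tilde e_u$ in place of $e_u$. The first identity in \eqref{eq:etilde} gives the following.

\begin{quote}
{\bf Locality.} If $v\notin B$, then $\tilde\Pi_v$ vanishes on $\sH_B$. If $v\in B$, then $\tilde\Pi_v$ preserves $\sH_B$, and acts there by the same formula with $w$ ranging over $B\setminus\{v\}$.
\end{quote}

In particular, $\tilde\Pi_v$ is also well defined when $V=W$. The $\tilde\Pi_v$, $v\in V$, are mutually orthogonal projections. Set
\[K_v=\tilde\Pi_v(R_v-I)\tilde\Pi_v,\qquad\tilde O=I+\sum_vK_v.\]
The sum has finitely many nonzero terms on each $\sH_B$. The identity
\[\tilde O=\Big(I-\sum_v\tilde\Pi_v\Big)+\sum_v\tilde\Pi_vR_v\tilde\Pi_v\]
shows that $\tilde O$ is block diagonal, with blocks that are self-adjoint contractions. So $\tilde O$ is a self-adjoint contraction. Define
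\[\tilde\psi=U_T\tilde OU_{T-1}\cdots\tilde OU_0\psi_0,\qquad q_V(D)=\sum_{v\in D}\|\tilde\Pi_v\tilde\psi\|^2.\]
Then $0\leq q_V(D)\leq1$ for all $V$ and $D$, \emph{however large $V$ is compared with $N$}.

\begin{claim}\label{claim:ideal}
For finite $V$, $|p_V(D)-q_V(D)|\leq10\,(T+1)\,|V|^2N^{-1/2}$.
\end{claim}

Indeed, replacing the factors of \eqref{eq:Pi} one at a time gives $\|\Pi_v-\tilde\Pi_v\|\leq|V|N^{-1/2}$. Therefore $\|O-\tilde O\|\leq4|V|^2N^{-1/2}$ and $\|\psi-\tilde\psi\|\leq4T|V|^2N^{-1/2}$. The vectors $\sum_{v\in D}\Pi_v\psi$ and $\sum_{v\in D}\tilde\Pi_v\tilde\psi$ have norm at most $1$, and they differ by at most $(4T+1)|V|^2N^{-1/2}$. Their squared norms are $p_V(D)$ and $q_V(D)$, which proves the claim.

\step{The tree.} Take $V=W$. By locality, $\tilde O$ maps $\sH_B$ into $\sH_{B\cup B\Sigma}$. Thus $q_W$ is supported on $W_0\cup\dots\cup W_T$.

Any automorphism of the rooted tree, not necessarily preserving edge labels, permutes the tensor factors. It fixes $\psi_0$ and commutes with every $U_t$. It also commutes with $\tilde O$, because the lists are sorted. These automorphisms act transitively on each $W_\ell$, so $q_W$ is uniform on $W_\ell$. We define $\mu_\ell=q_W(W_\ell)$ and obtain
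\begin{equation}\label{eq:tree}
q_W(\{w:\ x_0w\in A\})=\sum_{\ell=0}^T\mu_\ell\,\nu_\ell(x_0,A).
\end{equation}

\step{Dependence on the size of the lift.} Put
\[k=2d(T+1),\qquad h(z)=\prod_{j=1}^{k-1}(1-jz)^k.\]

\begin{claim}\label{claim:rational}
Given $X$, $x_0$ and $A$, there is a real polynomial $g$ of degree at most $k^2$ such that
\[\EE\big[q_{X_M}(A\times[M])\big]=\frac{g(1/M)}{h(1/M)}\quad\text{for all }M>k,\]
and $g(0)$ equals the quantity in \eqref{eq:tree}.
\end{claim}

To prove this, write
\[q_V(\{v\})=\big\langle\psi_0,\ U_0^*\tilde O\cdots\tilde OU_T^*\;\tilde\Pi_v\;U_T\tilde O\cdots\tilde OU_0\,\psi_0\big\rangle\]
and expand each of the $2T$ copies of $\tilde O$ as $I+\sum_wK_w$. A term of the expansion is specified by a set $J$ of copies and a vertex $v_j$ for each $j\in J$. Read the product from right to left. By locality, the term vanishes unless each of the vertices $v$ and $v_j$ is either $o$ or an out-neighbour of some $v_i$ that appears further to the right. We discard the terms that fail this condition.

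For a remaining term, form the graph with vertices $o$, $v_j$ and $v_js$, and with an edge labelled $s$ from $v_j$ to $v_js$, for $j\in J$ and $s\in\Sigma$. An edge labelled $s_i^{-1}$ is regarded as the reversed edge labelled $s_i$. Edges with the same tail, head and label are identified. This graph has at most $k$ edges, and each of its vertices can be reached from $o$ by following letters of $\Sigma$. No vertex has two outgoing or two incoming edges with the same label $s_i$.

Call the isomorphism class of this labelled graph, together with $J$ and the marks $o$, $v$, $(v_j)_{j\in J}$, the \emph{pattern} $H$ of the term. Let $B$ be its vertex set. All operators in the term act within $\sH_B$, by formulas that involve only the pattern. The value of the term is therefore a number $c_H$ that does not otherwise depend on $V$. There are finitely many patterns, and
\begin{equation}\label{eq:patterns}
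q_V(D)=\sum_Hc_H\,{\rm inj}(H;V,D).
\end{equation}
Here ${\rm inj}(H;V,D)$ counts the injective label-preserving maps from $H$ to $V$ that send the root to $o$ and the mark $v$ into $D$.

Fix $H$. Since $H$ is connected, there is at most one label-preserving map $H\to X$ that sends the root to $x_0$. If there is none, or if it sends $v$ outside $A$, then $H$ contributes zero both for $X_M$ and in \eqref{eq:tree}.

Otherwise, let $n_x$ be the number of vertices of $H$ over $x\in X$. Let $m_{x,i}$ be the number of its edges labelled $s_i$ with tail over $x$. Write $(M)_n=M(M-1)\cdots(M-n+1)$, and assume $M>k$. There are $M^{-1}\prod_x(M)_{n_x}$ ways to place the vertices of $H$ injectively in the appropriate fibres, with the root at $o$. Each placement preserves the edges with probability $1/\prod_{x,i}(M)_{m_{x,i}}$. With $z=1/M$, we get
\begin{equation}\label{eq:count}
\EE\big[{\rm inj}(H;X_M,A\times[M])\big]=z^{\beta}\;\frac{\prod_x\prod_{0\leq j<n_x}(1-jz)}{\prod_{x,i}\prod_{0\leq j<m_{x,i}}(1-jz)},
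\end{equation}
where $\beta=\#\text{edges}-\#\text{vertices}+1\geq0$.

The denominator in \eqref{eq:count} divides $h(z)$. The numerator, including $z^\beta$, has degree at most $\beta+\#\text{vertices}-1\leq k$. Multiplying \eqref{eq:count} by $h(z)$ thus gives a polynomial of degree at most $k+k(k-1)=k^2$. Its value at $0$ is $1$ if $H$ is a tree and $0$ otherwise.

This value is exactly ${\rm inj}(H;W,\{w:x_0w\in A\})$. Indeed, a pattern with a cycle does not embed in $W$. A pattern without cycles embeds uniquely, by sending each vertex to the word read on the path from the root. Summing over $H$ in \eqref{eq:patterns} proves the claim. The resulting polynomial is real because it takes real values at all points $1/M$, $M>k$.

\step{Wrapping up.} We may assume $M\geq2k^4$, since otherwise $\epsilon\geq1$. For every integer $M'>k$ we have $0\leq q_{X_{M'}}\leq1$ and $0<h(1/M')\leq1$, so $0\leq g(1/M')\leq1$. Proposition~\ref{prop:poly} in the Appendix gives $|g(1/M)-g(0)|\leq8k^8/M$. Also
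\[\Big|\frac{g(1/M)}{h(1/M)}-g(1/M)\Big|\leq1-h(1/M)\leq\frac{k^3}{M}.\]
So the expectation in Claim~\ref{claim:rational} is within $9k^8/M$ of \eqref{eq:tree}. Claim~\ref{claim:ideal}, with $|V|=|X|M$, finishes the proof.
\end{proof}

\section{Sampling from general chains}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For the upper bound, take $\mu$ as in the definition of $\Trmix^P(\delta)$, sample $\ell$ from $\mu$, and run the simple random walk on the cover for $\ell$ steps. This uses at most $\Trmix^P(\delta)$ queries and is $\delta$-accurate.

For the lower bound, let $T=\Talg^P(\delta)$ and fix $\eta>0$. We use the directed case of Lemma~\ref{lem:lift} for the first assertion, and the undirected case for the second.

\step{A cover to be lifted.} Choose $r\geq\max\{2,T/\eta\}$ such that $rP$ has integer entries. Since $\pi$ is rational, there are disjoint finite sets $X^x$, $x\in E$, with sizes proportional to $\pi(x)$. Give each point of $X^x$ exactly $rP(x,y)$ outgoing edges that are to end in $X^y$. By stationarity, $r|X^y|$ edges are to end in $X^y$, so we can choose their heads to make every in-degree equal to $r$.

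If $P$ is reversible, the number of edges from $X^x$ to $X^y$ equals $rP(y,x)|X^y|$. In that case we give each point of $X^y$ exactly $rP(y,x)$ of them, so that the reversed edges also project to $P$.

By K\"onig's theorem, the edges decompose into $r$ permutations. Let $X$ be one orbit of the resulting action of $F$, and let $\kappa:X\to E$ be the natural map. It is onto because $P$ is irreducible. Then $X$ is a cover of $P$, and so is every connected lift of $X$.

The lift $X_M$ is connected with probability $1-O(1/M)$. To see this, fix a spanning tree of $X$. At least two of the $r|X|$ edges $(x,xs_i)$ lie outside it. The two cycles they determine induce independent uniform permutations of the fibre over the root. The probability that these have a common nonempty proper invariant set is at most $\sum_{1\leq j\leq M/2}\binom Mj^{-1}=O(1/M)$.

\step{Applying the lemma.} Take $M$ large and then $b$ large. We can ensure that $\epsilon\leq\eta$ in \eqref{eq:error}, and that with probability at least $1-\eta$ the lift is connected and its strings are distinct. Apply Lemma~\ref{lem:lift} to a $\delta$-accurate algorithm with $T$ queries for the parameters $d$, $b$ and $|X|M$. For all $x_0\in X$ and $A\subset E$,
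\[\sum_{\ell=0}^T\mu_\ell\,\nu_\ell(x_0,\kappa^{-1}(A))\geq\pi(A)-\delta-2\eta.\]
In the directed case, $\nu_\ell(x_0,\kappa^{-1}(A))=P^\ell(\kappa(x_0),A)$. In the undirected case these two numbers differ by at most $T/d\leq\eta$. This is because a uniform word of length $\ell$ is reduced with probability at least $1-\ell/d$, and is then uniform in $W_\ell$.

Increase $\mu_0$ so that $\mu\in M_1(T)$. We obtain
\[\sum_{\ell=0}^T\mu_\ell P^\ell(x,A)\geq\pi(A)-\delta-3\eta\qquad(x\in E,\ A\subset E).\]
Since $\eta$ is arbitrary and $M_1(T)$ is compact, some $\mu\in M_1(T)$ satisfies this with $\eta=0$. Hence $\Trmix^P(\delta)\leq T$.
\end{proof}

\section{Sampling and hitting for reversible chains}\label{sec:reversible}

To control relaxation times we use Friedman's theorem \cite[Theorem 1.1]{Friedman} in degree $4$, where $2\sqrt3<7/2$. It provides a universal $C_0$ such that two independent uniform permutations $\sigma_1,\sigma_2$ of $[m]$ satisfy, with probability at least $1-C_0/m$,
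\begin{equation}\label{eq:expander}
\sum_{y\in[m]}\sum_{i=1}^2\big(f(y)-f(\sigma_iy)\big)^2\geq\frac12\sum_{y\in[m]}\big(f(y)-\bar f\,\big)^2\quad\text{for all }f:[m]\to\mathbb{R}.
\end{equation}
Here $\bar f$ is the average of $f$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[j=\lfloor b/40\rfloor,\qquad L=\lfloor\sqrt{\tau/80}\rfloor,\qquad T=\lfloor L^2j/64\rfloor,\qquad M=2^{5j}.\]
The hypothesis $\tau\leq2^{b/200}$ gives $L\leq2^{j/10}$. Taking $\tau_0$ large, we may assume that $L\geq32$ and that $j$ exceeds any given universal constant. Then $T$ is at least a constant multiple of $\tau b$, and $16j\leq T\leq2^{j/4}-1$. It suffices to consider algorithms with exactly $T$ queries.

\step{The base graph.} Let $Y$ be a set of size $8^j$ with permutations $\sigma_1,\sigma_2$ satisfying \eqref{eq:expander}. For each $y\in Y$ and $i\in\{1,2\}$, join $y$ to $\sigma_iy$ by a path with $L$ edges and $L-1$ new vertices. Call the resulting set $X$, so that $|X|=8^j(2L-1)\leq2^{4j}$.

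We use the undirected case with $r=4$ and $d=8$. For $i=1,2$, the generator $s_i$ moves each point one step along the paths of type $i$, and fixes the interior points of the other paths. The generators $s_3$ and $s_4$ fix every point of $X$.

For $f:X\to\mathbb{R}$, let $\sD_{y,i}$ be the sum of the squared increments of $f$ along the path indexed by $(y,i)$. With inner products taken in counting measure,
\[\sD:=\sum_{y,i}\sD_{y,i}=8\,\langle f,(I-P_X)f\rangle.\]
Every $x$ on the path $(y,i)$ satisfies $(f(x)-f(y))^2\leq L\sD_{y,i}$. Let $\bar f$ be the average of $f$ over $Y$. Then \eqref{eq:expander} gives $\sum_{y\in Y}(f(y)-\bar f)^2\leq2L\sD$. The first $L$ points of the paths cover $X$, so
\[\sum_{x\in X}(f(x)-\bar f)^2\leq\sum_{y,i}L\,\big(2L\sD_{y,i}+2(f(y)-\bar f)^2\big)\leq10L^2\sD.\]
Thus $X$ has relaxation time at most $80L^2\leq\tau$.

\step{The lift.} Call a realization of $X_M$ and its strings \emph{good} if the strings are distinct and $s_3,s_4$ satisfy \eqref{eq:expander} on every fibre. The probability of this is at least $1-|X|^2M^22^{-b}-C_0|X|/M\geq1/2$.

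The walk on $X_M$ preserves the functions that are constant on fibres, and acts on them as $P_X$. It also preserves their orthogonal complement, which consists of the functions with mean zero on each fibre. For such a function $f$ on a good lift, the edges labelled $s_3$ and $s_4$ alone give
\[8\,\langle f,(I-P_{X_M})f\rangle\geq\tfrac12\|f\|^2.\]
A good lift is therefore connected, with relaxation time at most $\max\{80L^2,16\}\leq\tau$. It belongs to $\sG(\tau,b)$.

\step{A large set that is slow to reach.} Fix $x_0\in Y$. Let $B\subset X$ be the union of the paths that have an end within distance $j-1$ of $x_0$ in the graph $(Y,\sigma_1,\sigma_2)$. Then $|B|\leq4\cdot4^j(L+1)\leq2^{3-j}|X|$. Put $A_0=X\setminus B$ and $A=A_0\times[M]$.

\begin{claim}\label{claim:slow}
For all $\ell\leq T$, $\nu_\ell(x_0,A_0)\leq2^{1-j}$.
\end{claim}

Let $(Z_t)$ be the simple random walk on $F$ from the identity, and let $\theta$ be the time at which it first reaches $W_T$. Its position on first reaching $W_\ell$ is uniform, and $(x_0Z_t)$ is the simple random walk on $X$. Therefore
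\[\nu_\ell(x_0,A_0)\leq\PP(H_{A_0}\leq\theta)\leq\PP(\theta>2T)+\PP(H_{A_0}\leq2T).\]
Each step increases the word length of $Z_t$ with conditional probability at least $7/8$. If $\theta>2T$, fewer than $3T/2$ of the first $2T$ steps do so. Hoeffding's inequality gives $\PP(\theta>2T)\leq e^{-T/16}\leq2^{-j}$.

To bound the other term, divide the walk on $X$ into \emph{crossings}. A crossing starts at a point of $Y$ and ends when the walk has traversed an entire path. During a crossing, let $\Delta_t$ be the distance along the current path from the end where the walk entered it, with $t$ counted from the start of the crossing. From $0$, this process moves to $1$ with probability $1/2$. Between $0$ and $L$, it moves by $+1$ or $-1$ with probability $1/8$ each. Hence $\Delta_t^2-t$ is a supermartingale until $\Delta_t=L$. By optional stopping, a crossing takes at most $L^2/16$ steps with probability at most $1/16$, conditionally on the past.

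The walk must complete $j$ crossings before it reaches $A_0$. If this happens by time $2T\leq L^2j/32$, then at least $j/2$ of the first $j$ crossings take at most $L^2/16$ steps. The probability of this is at most $2^j16^{-j/2}=2^{-j}$, which proves the claim.

With our parameters, the error \eqref{eq:error} is at most $9\cdot2^{32-3j}+10\cdot2^{-7j/4}\leq2^{-j}$. By Lemma~\ref{lem:lift} and Claim~\ref{claim:slow}, every algorithm with at most $T$ ordinary queries, started from $(x_0,1)$, satisfies
\begin{equation}\label{eq:ordinary}
\PP(\text{the output names a vertex of }A)\leq3\cdot2^{-j}.
\end{equation}

\step{Membership queries.} Now suppose that each query also flips an extra answer bit when $u$ names a vertex of $A$. We use the hybrid argument of Bennett, Bernstein, Brassard and Vazirani \cite{BBBV}.

Fix the lift and the strings, and run the algorithm with these flips suppressed. For $0\leq t\leq T$, let $p_t$ be the probability that measuring the name register just after $U_t$ gives the name of a vertex of $A$. The run up to $U_t$ is an algorithm with $t$ ordinary queries, so \eqref{eq:ordinary} gives $\EE[p_t]\leq3\cdot2^{-j}$.

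The two query operators agree unless $u$ names a vertex of $A$. Exchanging them one at a time shows that the final states of the two runs differ in norm by at most $2\sum_{t<T}\sqrt{p_t}$. The actual success probability is therefore at most
\[\Big(\sqrt{p_T}+2\sum_{t<T}\sqrt{p_t}\Big)^2\leq4(T+1)\sum_{t=0}^Tp_t.\]
The expectation of the right-hand side is at most $12(T+1)^22^{-j}\leq12\cdot2^{-j/2}$. Good realizations have probability at least $1/2$, so on one of them the success probability is at most $24\cdot2^{-j/2}$. Since $|A|\geq(1-2^{3-j})|X_M|$ and $j=\lfloor b/40\rfloor$, the theorem follows with a small enough $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
Put $b=n/2$ and $\tau'=\tau/(51n^3)$. If $C$ is large, then $n$ is large and $\tau_0\leq\tau'\leq2^{b/200}$. We encode each graph in $\sG(\tau',b)$ as a subset of $\{0,1\}^n$.

\step{The encoding.} Let $v$ be a vertex with name $u$. Let $S_v$ consist of all pairs $(u,u^*)$ and $(u^*,u)$, where $u^*$ is obtained from $u$ by replacing its first $i$ bits, for some $0\leq i\leq b$, by those of the name of a neighbour of $v$. Put $\xi_v=(u,u)$ and $S=\bigcup_vS_v$.

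Then $|S_v|\leq17b$ and $|S|\geq|V|$. Each point lies in at most two of the sets $S_v$. Every point of $S_v$ is joined to $\xi_v$ by a path of length at most $b$ inside $S_v$. If $v$ and $w$ are neighbours, the pair formed by their names lies in $S_v\cap S_w$.

\step{The relaxation time.} For $f:S\to\mathbb{R}$, let $\sD$ and $\sD_v$ be the sums of the squared increments of $f$ over the edges of the cube inside $S$ and $S_v$, respectively. Then $\sum_v\sD_v\leq2\sD$. For $\xi\in S_v$ and for neighbours $v,w$,
\[(f(\xi)-f(\xi_v))^2\leq b\sD_v,\qquad(f(\xi_v)-f(\xi_w))^2\leq2b(\sD_v+\sD_w).\]
Let $\bar f$ be the average of the numbers $f(\xi_v)$. The graph has relaxation time at most $\tau'$, so $\sum_v(f(\xi_v)-\bar f)^2\leq2\tau'b\sum_v\sD_v\leq4\tau'b\sD$. It follows that
\[\sum_{\xi\in S}(f(\xi)-\bar f)^2\leq17b\sum_v\big(2b\sD_v+2(f(\xi_v)-\bar f)^2\big)\leq204\,b^2\tau'\sD.\]
The Metropolis chain has Dirichlet form $\sD/n$ in counting measure. It is thus irreducible, with relaxation time at most $204\,nb^2\tau'=\tau$.

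\step{The reduction.} Two graph queries, one for each half of a point $\xi$, decide whether $\xi\in S$. If so, they also find a vertex $v$ with $\xi\in S_v$. Two more queries erase the answers.

Suppose the sampler for $S$ makes $q$ membership queries. Start it from $\xi_o$ and convert its output to a vertex in this way. The result is an algorithm on $\sG(\tau',b)$ with $4q+2$ queries. For any $A\subset V$, at most $17b\,|V\setminus A|$ points of $S$ are converted to vertices outside $A$. With $c$ as in Theorem~\ref{thm:main}, this algorithm therefore outputs a vertex of any set $A$ of size at least $(1-2^{-cb})|V|$ with probability at least
\[\tfrac12-17b\,2^{-cb}>2^{-cb}.\]
Theorem~\ref{thm:main} forces $4q+2>c\,\tau'b=c\,\tau/(102n^2)$. For large $C$ the right-hand side exceeds $4$, and the corollary follows with a smaller constant.
\end{proof}

\appendix
\section*{Appendix: the polynomial estimate}

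The estimate below is of a known type \cite{Zhandry1,CGTV}. We include its short proof.

\begin{proposition}\label{prop:poly}
Let $g$ be a real polynomial of degree at most $D\geq1$, and suppose that $|g(1/M)|\leq1$ for all integers $M\geq2D^2$. Then $|g(1/M)-g(0)|\leq8D^4/M$ for all such $M$.
\end{proposition}

\begin{proof}
Put $M_0=2D^2$, and let $m$ be the maximum of $|g|$ on $[0,1/M_0]$. Markov's inequality for polynomials states that $\max|g'|\leq(2D^2/l)\max|g|$ on any interval of length $l$. Hence $|g'|\leq M_0^2m$ on $[0,1/M_0]$.

Every point of this interval lies within $1/(2M_0^2)$ of some $1/M$ with $M\geq M_0$. Therefore $m\leq1+m/2$, that is, $m\leq2$. It follows that $|g'|\leq2M_0^2=8D^4$ on the interval, which gives the result.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Aaronson and Y. Shi. Quantum lower bounds for the collision and the element distinctness problems. \emph{J. ACM} 51 (2004).
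\bibitem{AAKV} D. Aharonov, A. Ambainis, J. Kempe and U. Vazirani. Quantum walks on graphs. \emph{STOC} 2001.
\bibitem{AT} D. Aharonov and A. Ta-Shma. Adiabatic quantum state generation and statistical zero knowledge. \emph{STOC} 2003.
\bibitem{Aldous} D. Aldous. Some inequalities for reversible Markov chains. \emph{J. London Math. Soc.} 25 (1982).
\bibitem{ALW} D. Aldous, L. Lov\'asz and P. Winkler. Mixing times for uniformly ergodic Markov chains. \emph{Stochastic Process. Appl.} 71 (1997).
\bibitem{ACL} A. Ambainis, A. M. Childs and Y.-K. Liu. Quantum property testing for bounded-degree graphs. \emph{RANDOM} 2011.
\bibitem{AGJK} A. Ambainis, A. Gily\'en, S. Jeffery and M. Kokainis. Quadratic speedup for finding marked vertices by quantum walks. \emph{STOC} 2020.
\bibitem{Apers} S. Apers. Quantum walk sampling by growing seed sets. \emph{ESA} 2019.
\bibitem{BBBV} C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.} 26 (1997).
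\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026.
\bibitem{CH} F. Chierichetti and S. Haddadan. On the complexity of sampling vertices uniformly from a graph. \emph{ICALP} 2018.
\bibitem{CCDFGS} A. M. Childs, R. Cleve, E. Deotto, E. Farhi, S. Gutmann and D. A. Spielman. Exponential algorithmic speedup by a quantum walk. \emph{STOC} 2003.
\bibitem{Friedman} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{LPW} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.
\bibitem{LP} N. Linial and D. Puder. Word maps and spectra of random graph lifts. \emph{Random Structures Algorithms} 37 (2010).
\bibitem{LC} G. H. Low and I. L. Chuang. Optimal Hamiltonian simulation by quantum signal processing. \emph{Phys. Rev. Lett.} 118 (2017).
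\bibitem{Oliveira} R. I. Oliveira. Mixing and hitting times for finite Markov chains. \emph{Electron. J. Probab.} 17 (2012).
\bibitem{OBD} D. Orsucci, H. J. Briegel and V. Dunjko. Faster quantum mixing for slowly evolving sequences of Markov chains. \emph{Quantum} 2 (2018).
\bibitem{PS} Y. Peres and P. Sousi. Mixing times are hitting times of large sets. \emph{J. Theoret. Probab.} 28 (2015).
\bibitem{Richter} P. C. Richter. Quantum speedup of classical mixing processes. \emph{Phys. Rev. A} 76 (2007).
\bibitem{Szegedy} M. Szegedy. Quantum speed-up of Markov chain based algorithms. \emph{FOCS} 2004.
\bibitem{WA} P. Wocjan and A. Abeyesinghe. Speedup via quantum sampling. \emph{Phys. Rev. A} 78 (2008).
\bibitem{Zhandry1} M. Zhandry. How to construct quantum random functions. \emph{FOCS} 2012.
\bibitem{Zhandry2} M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. \emph{CRYPTO} 2019.
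\end{thebibliography}

\end{document}
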